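\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\ZZ}{{\bf Z}}
\newcommand{\CC}{{\bf C}}
\newcommand{\PP}{{\bf P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\even}{\ {\rm even}}

\title{Minimal generators for the ideal of a Kummer variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the ideal of every Kummer variety of dimension $g\geq 3$ in
$\PP^{2^g-1}$ with no vanishing even theta constant. It is generated by the first
derivatives of one explicit family of quartics. The minimal generators are the
cubics and exactly $(3^g+1)/2-2^g$ quartics, and the cubics alone generate the ideal
in all degrees other than four. Allowing vanishing theta constants, we obtain
determinantal equations for the Kummer variety of every indecomposable principally
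polarized abelian variety of dimension $g\geq 3$. We also show that van Geemen's
construction from generalized Igusa equations gives all quartic equations of a
general Kummer variety.
\end{abstract}

\maketitle

\section*{Introduction}
A Kummer surface in $\PP^3$ has one equation, a quartic. The Kummer threefold of a
non-hyperelliptic curve of genus three lies in $\PP^7$, and its ideal is minimally
generated by eight cubics and six quartics, a description that goes back to Wirtinger
(see \cite[Section 2]{RSSS}). Coble \cite{Co} found that the eight cubics are the
derivatives of a single quartic. In this paper we find the corresponding description
in every dimension.

Let $K\subset\PP^{2^g-1}$ be the Kummer variety of an indecomposable complex
principally polarized abelian variety $A$, and let $I$ be its homogeneous ideal.
Suppose that no even theta constant vanishes. Then $K$ is projectively normal \cite{Sa},
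it lies on no quadric, and $I$ is generated in degree at most four \cite{Kh}.
Beauville \cite{B} showed that the cubics in $I$ are spanned by derivatives of
Heisenberg invariant quartics. His dimension count also shows that at least
$(3^g+1)/2-2^g$ quartic generators are needed. He conjectured that the cubics
nevertheless define $K$ as a scheme, as they do for $g=3$ by \cite{NR} and \cite{L}.
Van Geemen \cite{vG} constructed quartic equations from the relations among the
Heisenberg invariant quartics, with explicit examples for $g\leq 5$.

To state the main result, let $\theta_m$ be the theta functions with characteristics,
let $\theta=\theta_0$, and let $Q_m(x)$ be the classical quadrics on $\PP^{2^g-1}$
(see Section \ref{add}). For $w\in\CC^g$ put
$$
G(w,x)\,:=\,\sum_{m\even}\frac{\theta_m(2w)}{\theta_m(0)}\,Q_m(x)^2~.
$$

\medskip
\noindent{\bf Theorem.} {\it Assume that $g\geq 3$ and that no even theta constant of
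$A$ vanishes. Then $I$ is generated by the cubics and quartics
$$
\frac{\partial G}{\partial x_\sigma}(w,x),\qquad
\frac{\partial G}{\partial w_j}(w,x)\qquad\qquad(\theta(w)=0)~.
$$
A minimal set of generators consists of $\binom{2^g+2}{3}-\frac12(6^g+2^g)$ cubics
and $\frac12(3^g+1)-2^g$ quartics. The cubics generate $I$ in every degree other than
four.}
\medskip

This is Theorem \ref{main}. Its last assertion is a stronger form of Beauville's
conjecture for Kummer varieties. The quartic generators have an intrinsic meaning: they
are dual to the restrictions of the even third order theta functions to the theta
divisor.

The theorem is deduced from a presentation of the module of theta functions of even
order (Theorem \ref{module}), in which theta constants are allowed to vanish. That
presentation also shows that {\it every} $K$ with $g\geq3$ is defined, as a scheme, by
the maximal minors of an explicit matrix of linear forms (Theorem \ref{det}). In Section
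\ref{igusa} we return to the method of \cite{vG}. We give a closed formula for all
Heisenberg invariant quartic equations in terms of the second order theta constants, we
show that these equations define $K$ near a general point, and we prove that the
equations constructed in \cite{vG} span all quartic equations of a general $K$.

The proofs use only the addition formula and the irreducibility of the theta divisor.
The idea of producing relations by twisting with a variable point of the dual abelian
variety is due to Kempf \cite{Ke} and was developed by Pareschi \cite{P}. With it,
Pareschi and Popa \cite[Theorem 6.1]{PP} showed that no quartic generators occur for the
square of an ample line bundle without base divisor; see \cite{T} and \cite{Ca} for
related results on Kummer varieties. A principal polarization does have a base divisor,
and we compute exactly what it contributes.

Our results describe the fibres of the universal Kummer variety. We do not determine
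its bihomogeneous ideal, which contains the equations of the moduli space, and we make
no claim about the Schottky-Jung relations.

\section{Basics}

\subsection{Theta functions}\label{theta}
Fix $\tau$ in the Siegel upper halfspace of genus $g\geq2$. Let $\Pi=\ZZ^g+\ZZ^g\tau$
and $A=\CC^g/\Pi$. We write $x\cdot y=\sum x_iy_i$. For $m=(\epsilon,\epsilon')$ with
$\epsilon,\epsilon'\in\{0,1\}^g$ let
$\theta_m(z)=\theta[{}^\epsilon_{\epsilon'}](\tau,z)$, as in \cite[1.1]{vG}. This
function, and $m$, are even or odd according to the parity of $\epsilon\cdot\epsilon'$.
Let $D\subset A$ be the divisor of $\theta=\theta_0$. For $w\in\CC^g$ we write $w\in D$
if $\theta(w)=0$. The divisor $D$ is reduced, no non-zero translation preserves it, and
it is irreducible if $A$ is indecomposable.

For $c\in\CC^g$ let $H_k(c)$ be the space of entire functions of $z$ with the same factor
of automorphy as $\theta(z)^{k-1}\theta(z+c)$, and let $H_k=H_k(0)$. It has dimension
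$k^g$ and it is spanned by the products $\prod_{i=1}^k\theta(z+c_i)$ with $\sum c_i=c$.
The subspace $H_k^+\subset H_k$ of even functions has dimension $(k^g+2^g)/2$ for $k$ even
and $(k^g+1)/2$ for $k$ odd. Koizumi's theorem (\cite{Ko}, \cite[Section 7.3]{BL}) gives:
\begin{equation}\label{koi}
H_2\otimes H_k(c)\,\longrightarrow\, H_{k+2}(c)\quad\mbox{is surjective for }k\geq 3~.
\end{equation}

Let $\Theta(z)\in\CC^{2^g}$ be the vector of the second order theta functions
$\Theta[\sigma](z)=\theta[{}^\sigma_0](2\tau,2z)$, with $\sigma\in(\ZZ/2\ZZ)^g$. These
functions are even. We use the following bases:
$$
\Theta[\sigma](z+w)\quad\mbox{of}\quad H_2(2w),\qquad\qquad
\theta_m(2z+w)\quad\mbox{of}\quad H_4(2w)~.
$$
The basis vector $\theta_m(2z)$ of $H_4$ is denoted by $y_m$.

\subsection{The Kummer variety}\label{kum}
Let $S=\CC[\ldots,x_\sigma,\ldots]$ and let $V=S_1$. We identify $V$ with $H_2$ by
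$x_\sigma\mapsto\Theta[\sigma](z)$. If $A$ is indecomposable, then $z\mapsto\Theta(z)$
embeds $A/\{\pm1\}$ in $\PP^{2^g-1}$ (\cite[Theorem 4.8.1]{BL}). The image is $K$, and
$I_d$ is the kernel of $S_d\rightarrow H_{2d}^+$. If no even theta constant $\theta_m(0)$
vanishes, then $A$ is indecomposable.

\subsection{The addition formula}\label{add}
For $m=(\epsilon,\epsilon')$ define a bilinear form on $\CC^{2^g}$ by
$$
Q_m(x,\xi)\,:=\,\sum_\sigma(-1)^{\sigma\cdot\epsilon'}x_\sigma\xi_{\sigma+\epsilon},
\qquad Q_m(x)\,:=\,Q_m(x,x)~.
$$
These $4^g$ forms are a basis of $V\otimes V$. They are symmetric for even $m$ and
alternating for odd $m$. The classical addition formula is
\begin{equation}\label{ad}
Q_m(\Theta(a),\Theta(b))\,=\,\theta_m(a+b)\,\theta_m(a-b)~.
\end{equation}
Summing first over $\epsilon'$ one finds
\begin{equation}\label{sum}
\sum_m Q_m(x,\xi)Q_m(x',\xi')\,=\,2^g\,(x\cdot x')(\xi\cdot\xi')~,
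\end{equation}
and therefore
\begin{equation}\label{inv}
(x\cdot\Theta(a))\,(\xi\cdot\Theta(b))\,=\,
2^{-g}\sum_m Q_m(x,\xi)\,\theta_m(a+b)\,\theta_m(a-b)~.
\end{equation}

\section{Relations between theta functions}

\subsection{The linear relations}
Let
$$
R_k\,:=\,\ker(V\otimes H_k\longrightarrow H_{k+2})~.
$$
For $w\in\CC^g$ and $f\in H_{k-2}(-2w)$ we define
$$
r_w(f)\,:=\,\sum_\sigma x_\sigma\otimes\Theta[\sigma](z+w)f(z)\qquad(\in V\otimes H_k)~.
$$
By \eqref{ad}, its image in $H_{k+2}$ is $\theta(w)\theta(2z+w)f(z)$. Thus $r_w(f)\in R_k$
for $w\in D$. The next proposition says that there are no other relations. Its proof is
a version of Wirtinger duality.

\subsection{Proposition}\label{span}
For $k\geq 3$, the space $R_k$ is spanned by the $r_w(f)$ with $w\in D$ and
$f\in H_{k-2}(-2w)$.

\begin{proof}
Let $\Lambda\subset\ZZ^k$ be the orthogonal complement of $(1,\ldots,1)$ and
$(1,-1,0,\ldots,0)$. These two vectors are orthogonal and span a primitive sublattice,
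so $\det\Lambda=2k$. The points of $\Lambda\otimes\CC^g$ are the
$$
\zeta\,=\,(w,w,c_1,\ldots,c_{k-2})\qquad\mbox{with}\quad 2w+\sum c_i=0~.
$$
Let $\cM$ be the restriction to the abelian variety $X=\Lambda\otimes A\subset A^k$ of the
line bundle defined by $\vartheta(\zeta)=\prod_{i=1}^k\theta(\zeta_i)$. Then
$h^0(X,\cM)=(\det\Lambda)^g=(2k)^g$.

To a linear form $\varphi$ on $V\otimes H_k$ we associate the function
$$
F_\varphi(\zeta)\,:=\,\varphi\Big(r_w\Big(\prod_i\theta(z+c_i)\Big)\Big)~.
$$
The dual of $V\otimes H_k$ is spanned by the evaluations $v\otimes f\mapsto v(c)f(a)$ with
$a,c\in\CC^g$. For such an evaluation, \eqref{ad} gives
$$
F_\varphi(\zeta)\,=\,\theta(w+a+c)\,\theta(w+a-c)\prod_i\theta(c_i+a)\,=\,\vartheta(\zeta+t),
$$
where $t=(a+c,a-c,a,\ldots,a)$ runs over $\Lambda^\perp\otimes\CC^g$. As $t$ is orthogonal
to $\Lambda$, this function is a section of $\cM$.

The span of these sections is stable under the theta group of $\cM$. Indeed, the
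translations which preserve $\cM$ are represented by the $\gamma\in\Lambda^*\otimes\Pi$.
Since $\Lambda$ is primitive, $\Lambda^*$ is the orthogonal projection of $\ZZ^k$. So
$\gamma+t'\in\Pi^k$ for some $t'\in\Lambda^\perp\otimes\CC^g$, and a lift of $\gamma$ to the
theta group maps $\vartheta(\zeta+t)$ to a multiple of $\vartheta(\zeta+t-t')$. The theta
group acts irreducibly, hence $\varphi\mapsto F_\varphi$ maps $(V\otimes H_k)^*$ onto
$H^0(X,\cM)$. Both spaces have dimension $(2k)^g$, so this map is an isomorphism.

Suppose that $\varphi$ kills all $r_w(f)$ with $w\in D$. The coordinates
$w,c_2,\ldots,c_{k-2}$ identify $X$ with $A^{k-2}$, so the divisor $\theta(w)=0$ on $X$ is
reduced, and $F_\varphi$ is divisible by $\theta(w)$. The quotient is a section of the
line bundle defined by $\theta(w)\prod\theta(c_i)$. This bundle is obtained as before from
the orthogonal complement of $(2,1,\ldots,1)$ in $\ZZ^{k-1}$, which has determinant $k+2$.
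Thus these $\varphi$ form a space of dimension at most $(k+2)^g$. It contains the
annihilator of $R_k$, which has dimension $(k+2)^g$ by \eqref{koi}. So the two spaces
are equal.
\end{proof}

\subsection{The module defined by the linear relations}\label{N}
Consider the graded $S$-modules
$$
E\,:=\,\bigoplus_{d\geq2}H_{2d},\qquad\qquad N\,:=\,(S\otimes H_4)/S\cdot R_4~,
$$
where $H_{2d}$ has degree $d$. By \eqref{koi} the natural map $N\rightarrow E$ is
surjective. Let $J$ be its kernel. We have $N_2=H_4$ and $N_3=H_6$, so multiplication
gives a surjection $V\otimes H_6\rightarrow N_4$, and $J_4$ is the image of $R_6$.

For $w\in\CC^g$ let $\kappa_m(w)\in N_4$ be the image of $r_w(\theta_m(2z-w))$. It is
holomorphic in $w$. We write $\kappa=\kappa_0$. Since
$\theta(w)\theta(2z-w)=\Theta(z)\cdot\Theta(z-w)$, the element $\theta(w)\kappa(w)$ is the
class of $(x\cdot\Theta(z+w))(x\cdot\Theta(z-w))\in S_2\otimes H_4$. Thus \eqref{inv} gives
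\begin{equation}\label{kappa}
2^g\,\theta(w)\,\kappa(w)\,=\,\sum_{m\even}\theta_m(2w)\,Q_m(x)\,y_m\qquad(\in N_4)~.
\end{equation}
In particular, $\kappa$ is an even function of $w$.

\subsection{Theorem}\label{module}
Let $A$ be indecomposable of dimension $g\geq2$.
\begin{enumerate}
\item[(i)] The module $J$ is generated by the $\kappa(w)\in J_4$ with $w\in D$.
\item[(ii)] The map $\lambda\mapsto\lambda\circ\kappa$ on $N_4^*$ induces an isomorphism
$J_4^*\cong H_3^+/\theta H_2$. In particular, $\dim J_4=(3^g+1)/2-2^g$.
\item[(iii)] If $g\geq3$, then $J_d=0$ for all $d\neq4$.
\end{enumerate}

\begin{proof}
(i) Let $d\geq3$, and let $N'$ be a quotient of $N$ which maps onto $E$, bijectively in
degrees $d-1$ and $d$. Multiplication gives a surjection
$V\otimes H_{2d}\rightarrow N'_{d+1}$. We claim that
\begin{equation}\label{kos}
r_w(vf)\ \mbox{maps to zero in }N'_{d+1}\qquad(w\in D,\ v\in V,\ f\in H_{2d-4}(-2w))~.
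\end{equation}
In fact, the functions $f_\sigma=\Theta[\sigma](z+w)f(z)$ lie in $H_{2d-2}=N'_{d-1}$, and
the image of $r_w(vf)$ is $\sum x_\sigma(vf_\sigma)=v\sum x_\sigma f_\sigma$. In
$N'_d=H_{2d}$ we have $\sum x_\sigma f_\sigma=\theta(w)\theta(2z+w)f=0$.

First take $d=3$ and $N'=N$. By Proposition \ref{span}, $J_4$ is spanned by the
$\kappa_m(w)$ with $w\in D$. The function
$$
\theta_m(w)\,\theta_m(2z-w)\,=\,Q_m(\Theta(z),\Theta(z-w))
$$
lies in $V\cdot H_2(-2w)$, so \eqref{kos} shows that $\theta_m(w)\kappa_m(w)=0$ for $w\in D$.
For $m\neq0$ the divisor of $\theta_m$ is a translate of $D$ different from $D$. As $D$ is
irreducible, we get by continuity
\begin{equation}\label{van}
\kappa_m(w)\,=\,0\qquad(m\neq0,\ w\in D)~.
\end{equation}
Thus $J_4$ is spanned by the $\kappa(w)$ with $w\in D$.

Next take $N'=N/S\cdot J_4$, which agrees with $E$ in degrees at most four. Suppose that it
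agrees with $E$ in degrees at most $d$, with $d\geq4$. By \eqref{koi} we have
$H_{2d-2}(-2w)=V\cdot H_{2d-4}(-2w)$. Proposition \ref{span} and \eqref{kos} then show that
$R_{2d}$ maps to zero in $N'_{d+1}$. Hence $N'_{d+1}=E_{d+1}$, and by induction
$J=S\cdot J_4$.

\smallskip
(ii) The evaluation $v\otimes f\mapsto v(c)f(a)$ maps $r_w(\theta(2z-w))$ to
$$
p_{c,a}(w)\,:=\,\theta(w+a+c)\,\theta(w+a-c)\,\theta(w-2a)~.
$$
These functions of $w$ span $H_3$, and the evaluations span the dual of $V\otimes H_6$. As
$\kappa$ is even, it follows that $\lambda\circ\kappa\in H_3^+$ for all $\lambda\in N_4^*$.
By (i), $\lambda$ kills $J_4$ if and only if $\lambda\circ\kappa$ vanishes on $D$, that is,
lies in $\theta H_2$. It remains to show that all of $H_3^+$ occurs.

Let $e_{c,a}$ be the linear form $v\otimes v'\otimes f\mapsto v(c)v'(a)f(a)$ on
$V\otimes V\otimes H_4$. It kills $V\otimes R_4$, and
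$$
e_{c,a}(Q_m\otimes y_n)\,=\,\theta_m(c+a)\,\theta_m(c-a)\,\theta_n(2a)~.
$$
Add the same half period to $c$ and to $a$. This multiplies the right hand side by a
non-zero factor which does not depend on $m,n$, and by the value of a character of
$(\ZZ/2\ZZ)^{2g}$ at $m+n$. Every character occurs in this way. So a linear combination of
these translates is the form $e^0_{c,a}$ which agrees with $e_{c,a}$ on the
$Q_m\otimes y_m$ and is zero on the $Q_m\otimes y_n$ with $m\neq n$. Put
$$
\lambda\,:=\,e^0_{c,a}+e^0_{-c,-a}~.
$$
For odd $m$ the two summands cancel on $Q_m\otimes y_m$. Thus $\lambda$ kills
$\wedge^2V\otimes H_4$ as well as $V\otimes R_4$, and it defines a linear form on $N_4$. By
\eqref{inv} and \eqref{ad},
$$
2^{-g}\sum_m\theta_m(2w)\,e_{c,a}(Q_m\otimes y_m)\,=\,
(\Theta(c)\cdot\Theta(a+w))(\Theta(a)\cdot\Theta(a-w))\,=\,\theta(w)\,p_{c,a}(w)~.
$$
Now \eqref{kappa} gives $\lambda(\kappa(w))=p_{c,a}(w)+p_{c,a}(-w)$, and these functions span
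$H_3^+$.

\smallskip
(iii) By (i) it suffices to show that $v\kappa(w)=0$ in $N_5$ for all $v\in V$ and $w\in D$.
Write $v=x\cdot\xi$ with $\xi\in\CC^{2^g}$. For $a,b\in\CC^g$ let $\Psi(a,b)\in N_5$ be the
image of
$$
(x\cdot\Theta(z+a))\,(x\cdot\Theta(z+b))\,(\xi\cdot\Theta(z-a-b))\qquad(\in S_2\otimes H_6)~.
$$
It is symmetric in $a$ and $b$. Applying \eqref{inv} to the first and the last factor we get
$$
2^g\,\Psi(a,b)\,=\,\sum_m\theta_m(2a+b)\,Q_m(x,\xi)\,\kappa_m(b)~.
$$
For $b\in D$ only the term $m=0$ survives, by \eqref{van}. The symmetry therefore gives
$$
\theta(2a+b)\,v\kappa(b)\,=\,\theta(a+2b)\,v\kappa(a)\qquad(a,b\in D)~.
$$
Let $\lambda\in N_5^*$ and put $h(w)=\lambda(v\kappa(w))$. By the proof of (ii), $h\in H_3$.
The zero locus of $h$ on $D$ has dimension at least $g-2\geq1$, so it contains a point $b$
with $2b\neq0$ in $A$. For this $b$ we find $\theta(a+2b)h(a)=0$ for all $a\in D$. Since $D$
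is irreducible and is not preserved by the translation by $2b$, the function $h$ vanishes on
$D$. This holds for every $\lambda$, hence $v\kappa(w)=0$ for $w\in D$.
\end{proof}

\section{Equations for the Kummer variety}

\subsection{The even relations}\label{evenrel}
The involution $z\mapsto-z$ acts trivially on $V$, so it acts on the $S$-modules $N$ and $E$.
Let $N^+$ and $E^+$ be the invariant summands. Then $N^+=(S\otimes H_4^+)/S\cdot R_4^+$, and
$J\subset N^+$ by \eqref{kappa}. For $\xi\in\CC^{2^g}$, formula \eqref{inv} gives
$$
2^g\,r_w(\xi\cdot\Theta(z-w))\,=\,\sum_m\theta_m(2w)\,Q_m(x,\xi)\otimes y_m~.
$$
Taking even parts in Proposition \ref{span}, we see that $R_4^+$ is spanned by the elements
\begin{equation}\label{lin}
\sum_{m\even}\theta_m(2w)\,\frac{\partial Q_m}{\partial x_\sigma}\otimes y_m
\qquad(w\in D,\ \sigma\in(\ZZ/2\ZZ)^g)~.
\end{equation}
Let $M(x)$ be the matrix of linear forms with entries
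$\theta_m(2w)\,\partial Q_m/\partial x_\sigma$. Its columns are indexed by the even $m$ and
its rows by the pairs $(w,\sigma)$. Here $w$ runs over a finite subset of $D$ for which the
vectors $(\theta_m(2w))_{m\even}$ have the same span as for all $w\in D$.

\subsection{Theorem}\label{det}
Let $A$ be indecomposable of dimension $g\geq3$, possibly with vanishing theta constants.
Then $K$ is defined, as a scheme, by the minors of $M(x)$ of maximal size $2^{g-1}(2^g+1)$.

\begin{proof}
The matrix $M(x)$ is a presentation matrix of $N^+$. By Theorem \ref{module}, $N^+$ agrees
with $E^+$ in degrees at least five. Since $K\cong A/\{\pm1\}$, we have
$E_d^+=H^0(K,\cO_K(d))$, so the sheaf associated to $N^+$ is $\cO_K$. The maximal minors
generate its zeroth Fitting ideal, which is the ideal sheaf of $K$.
\end{proof}

\subsection{Theorem}\label{main}
Let $g\geq3$ and assume that no even theta constant of $A$ vanishes. Let $G(w,x)$ be as in
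the introduction and let $(I_3)$ be the ideal generated by $I_3$.
\begin{enumerate}
\item[(i)] The space $I_3$ is spanned by the cubics $(\partial G/\partial x_\sigma)(w,x)$
with $w\in D$. It has dimension $\binom{2^g+2}{3}-\frac12(6^g+2^g)$.
\item[(ii)] The module $I/(I_3)$ is concentrated in degree four. It is dual to
$H_3^+/\theta H_2$ and has dimension $\frac12(3^g+1)-2^g$.
\item[(iii)] The Heisenberg invariant quartics $(\partial G/\partial w_j)(w,x)$ with $w\in D$
lie in $I$, and they span $I/(I_3)$.
\end{enumerate}

\begin{proof}
By \eqref{ad} the map $S_2\rightarrow H_4^+$ sends $Q_m(x)$ to $\theta_m(0)y_m$. So it is an
isomorphism, and we identify $y_m$ with $Q_m(x)/\theta_m(0)$. In particular $I_1=I_2=0$.

Now $R_4^+$ is the inverse image of $I_3$ under $V\otimes S_2\rightarrow S_3$. This map sends
the element \eqref{lin} to $\frac12(\partial G/\partial x_\sigma)(w,x)$, so these cubics span
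$I_3$. By \eqref{koi} the map $S_3\rightarrow H_6^+$ is surjective, which gives the dimension.
This proves (i).

The relations among the generators $S_2$ of the module $S_{\geq2}$ are generated by the
linear ones. Therefore $N^+=S_{\geq2}/(I_3)$ and $J=I/(I_3)$. So (ii) follows from Theorem
\ref{module}.

Formula \eqref{kappa} says that the class of $G(w,x)$ modulo $(I_3)$ is
$2^g\theta(w)\kappa(w)$. Differentiating at a point $w\in D$ we get
$$
\frac{\partial G}{\partial w_j}(w,x)\,\equiv\,
2^g\,\frac{\partial\theta}{\partial w_j}(w)\,\kappa(w)\quad\bmod (I_3)~.
$$
The $\kappa(w)$ with $w\in D$ span $J$. The smooth points of $D$ are dense, so they suffice for
this. This proves (iii).
\end{proof}

\subsection{The case $g=2$}
There are no cubic equations, so $G(w,x)$ is identically zero for $w\in D$. The space $J_4$ is
one dimensional, and the $\partial G/\partial w_j$ are multiples of the equation of the Kummer
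surface. Theorem \ref{module}(iii) fails here. Its proof shows why: the zeros of $h$ on the
curve $D$ are the six two-torsion points on that curve.

\subsection{The case $g=3$}\label{g3}
For $w\in D$ the quartic $G(w,x)$ is Heisenberg invariant and singular along $K$, and by Theorem
\ref{main}(i) it is non-zero for general $w\in D$. There is only one such quartic up to a scalar
(\cite{Co}, \cite{B}). Thus the Coble quartic is
$$
\sum_{m\even}\frac{\theta_m(2w)}{\theta_m(0)}\,Q_m(x)^2\,=\,0\qquad(w\in D\ \mbox{general})~.
$$
Other formulas for it are given in \cite{RSSS}, \cite{GS} and \cite{DS}. The six remaining
generators are obtained by differentiating the same expression with respect to $w$.

\subsection{The cases $g\geq4$}
The first few numbers of minimal generators are as follows.
{\renewcommand{\arraystretch}{1.2}
$$
\begin{array}{l|cccc}
g&3&4&5&6\\ \hline
\mbox{cubics}&8&160&2080&22400\\
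\mbox{quartics}&6&25&90&301
\end{array}
$$
}
For example, a Kummer fourfold as in Theorem \ref{main} lies on $1820$ independent quartics,
and only $25$ of them are needed as generators. In every dimension $g\geq 3$, a quartic
equation on which the Heisenberg group acts by a non-trivial character lies in $(I_3)$, by
Theorem \ref{main}(iii).

\section{Generalized Igusa equations}\label{igusa}

\subsection{The Heisenberg invariant equations}\label{hinv}
In this section $g\geq3$, no even theta constant of $A$ vanishes, and $u=\Theta(0)$. The
$Q_m(x)$ with $m$ even are a basis of eigenvectors for the Heisenberg group on $S_2$, with
distinct characters of order at most two. So the $Q_m(x)^2$ span the space $S_{4,0}$ of
invariant quartics. Let $I_{4,0}=I\cap S_{4,0}$.

The invariant quartics define a finite morphism
$$
p\,:\,\PP^{2^g-1}\,\longrightarrow\,Y\,\subset\,\PP(S_{4,0}^*)
$$
onto a variety $Y$, which for $g=2$ is the Igusa quartic. By \cite[Proposition 2.5]{vG}, $I_{4,0}$
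consists of the invariant quartics which are singular at $u$. So the scheme $B$ defined by
$I_{4,0}$ is the inverse image under $p$ of the linear space spanned by the image of the
differential of $p$ at $u$. For $g=2$ this is the classical description of a Kummer surface as
a tangent hyperplane section.

\subsection{Proposition}\label{tangent}
The space $I_{4,0}$ is spanned by the quartics
$$
G_\xi(x)\,:=\,\sum_{m\even}\frac{Q_m(\xi)}{Q_m(u)}\,Q_m(x)^2
\qquad(\xi\in\CC^{2^g},\ \xi\cdot u=0)~.
$$
The scheme $B$ coincides with $K$ near a general point of $K$.

\begin{proof}
The map $\xi\otimes\xi\mapsto G_\xi$ extends to a linear surjection from the symmetric tensors
onto $S_{4,0}$. By \eqref{ad} and \eqref{sum},
$$
G_\xi(\Theta(z))\,=\,\sum_mQ_m(\xi)\,Q_m(\Theta(2z),u)\,=\,2^g\,(\xi\cdot\Theta(2z))\,(\xi\cdot u)~.
$$
So a symmetric tensor maps into $I$ if and only if its contraction with $u$ is zero. These
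tensors are spanned by the $\xi\otimes\xi$ with $\xi\cdot u=0$.

Let $\xi$ be a tangent vector at $\Theta(a)$ to the cone over $B$, and put
$f(z)=\xi\cdot\Theta(z)$. By \eqref{inv}, the derivative of $G(w,x)$ at $x=\Theta(a)$ in the
direction $\xi$ is
$$
2^{g+1}\,\theta(w)\,\big(\theta(w+2a)f(w-a)+\theta(w-2a)f(w+a)\big)~.
$$
For $w\in D$ the $\partial G/\partial w_j$ lie in $I_{4,0}$, so the gradient of this function of
$w$ vanishes on $D$. Hence the expression in brackets vanishes on $D$.

The subsets $\{w+c\in D\}$ and $\{w-c\in D\}$ of $D\times A$ are irreducible of dimension $2g-2$.
They are distinct, since otherwise $D$ would be preserved by the translation by $2w$ for every
$w\in D$. So for general $a$ the common zeros of $\theta(w+2a)$ and $\theta(w-2a)$ have
codimension two in $D$. As $D$ is Cohen-Macaulay, these two functions form a regular sequence,
and on $D$ we get
$$
f(w+a)\,=\,\theta(w+2a)\,s(w),\qquad s\in H^0(D,\cO_D(D))~.
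$$
This last space has dimension $g$, and $s=0$ only if $f(w+a)$ is a constant multiple of
$\theta(w)\theta(w+2a)$. Thus the $\xi$ form a space of dimension at most $g+1$. So the tangent
space to $B$ at the image of $a$ has dimension at most $g$, and the assertion follows from
$K\subset B$.
\end{proof}

\subsection{The equations of van Geemen}\label{vg}
We recall the two constructions in \cite{vG}. Let $P_T$ be the basis of $S_{4,0}$ from
\cite[2.3]{vG} and let $p_T$ be the corresponding coordinates. A generalized Igusa equation in
genus $g$ is a homogeneous polynomial $R$ in the ideal of $Y$. By \cite[Proposition 3.4]{vG} it
gives the equation
$$
F_R(u,x)\,=\,\sum_T\frac{\partial R}{\partial p_T}(p(u))\,P_T(x)\qquad(\in I_{4,0})~.
$$

Let $\chi$ be the non-trivial character of the Heisenberg group fixed in \cite[4.1]{vG}. There,
the $\chi$-eigenspace of $S_4$ is identified with the space of invariant quartics in genus $g-1$.
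By \cite[(4.1.a), (4.1.b)]{vG}, the equations of $K$ correspond to the quartics which are singular
at
$$
u'\,=\,\big(\ldots,\theta[{}^{\sigma\,0}_{0\,1}](2\tau,0),\ldots\big)\qquad(\in\CC^{2^{g-1}})~.
$$
For a generalized Igusa equation $R$ in genus $g-1$, let $\tilde F_{R,\chi}$ be the equation of $K$
which corresponds to $F_R(u',\cdot)$. By \cite[Proposition 4.2]{vG} and its proof, the coefficients
of $\tilde F_{R,\chi}$ are universal polynomials in $u$. The group $Sp(2g,\ZZ)$ transports these
universal equations to the other non-trivial characters.

\subsection{Theorem}\label{complete}
For every $g\geq3$ and general $\tau$, the equations $F_R$, the equations $\tilde F_{R,\chi}$ and
their transforms span $I_4$. Thus they generate $I$ in all degrees at least four.

\begin{proof}
Call a non-zero $u\in\CC^{2^g}$ regular if the differential of the map $(P_T)_T$ is injective at
$u$ and $Y$ is smooth at $p(u)$. This is a Zariski open condition. For regular $u$, the image of the
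differential is the tangent space to the cone over $Y$, and its annihilator is spanned by the
differentials of the equations $R$. So the $F_R(u,x)$ span the invariant quartics which are singular
at $u$.

We show that $u=u_1\otimes\cdots\otimes u_g$ is regular if each $u_i\in\CC^2$ is the vector of second
order theta constants of an elliptic curve. Write $m=(m_1,\ldots,m_g)$, so that $Q_m$ is the tensor
product of the forms $Q_{m_i}$. Consider first the $3^g$ characteristics with all $m_i$ even. The map
$\xi\mapsto(Q_m(u)Q_m(u,\xi))_m$ for these $m$ is a tensor product of injective maps
$\CC^2\rightarrow\CC^3$. So the differential is injective at $u$.

The $Q_m(x)$ for the remaining even $m$ vanish on the Segre variety $(\PP^1)^g$. They span a subspace
of codimension $3^g$ in $S_2$, so they span all quadrics through the Segre variety and therefore
define it. Suppose that $p(x)=p(u)$, that is, the $Q_m(x)^2$ are proportional to the $Q_m(u)^2$. Then
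$x=x_1\otimes\cdots\otimes x_g$, and the three even quadrics take the same values at $x_i$ and at
$u_i$, up to signs and a common factor. These quadrics embed $\PP^1$ as a conic, on which the
Heisenberg group acts by all sign changes. So $x$ lies in the Heisenberg orbit of $u$.

Thus the finite invariant map $p$ is an immersion at $u$, and its fibre through $u$ is a single
orbit. It follows that $Y$ has a single branch at $p(u)$ and that this branch is smooth. So $u$ is
regular.

For a diagonal period matrix both $u$ and $u'$ are, up to a non-zero scalar, tensor products of this
kind. Hence both are regular for general $\tau$. This proves that the equations span the parts of
$I_4$ for the trivial character and for $\chi$. The other characters follow by applying this to
finitely many translates of $\tau$ under $Sp(2g,\ZZ)$. The last assertion follows from Theorem
\ref{main}.
\end{proof}

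\subsection{Remark}
The introduction of \cite{vG} asks how the Coble quartic is related to the equations $F_R$ for $g=3$.
For general $\tau$, the $F_R$, with $R$ of arbitrary degree, span the seven dimensional space
$I_{4,0}$. By \eqref{ad} we have $G_{\Theta(w)}(x)=G(w,x)$ and $\Theta(w)\cdot u=\theta(w)^2$. So
$I_{4,0}$ is spanned by the $G_\xi$ with $\xi$ in the hyperplane $\xi\cdot u=0$, and the Coble quartic
is obtained by taking for $\xi$ a general point of $K$ in this hyperplane. The quotient of $I_{4,0}$
by the Coble quartic is the space of the six quartic generators.

\begin{thebibliography}{RSSS}

\bibitem[B]{B} A.\ Beauville, {\it The Coble hypersurfaces},
C.\ R.\ Math.\ Acad.\ Sci.\ Paris {\bf 337} (2003) 189--194; arXiv:math/0306097.

\bibitem[BL]{BL} C.\ Birkenhake, H.\ Lange, {\it Complex abelian varieties}, second edition,
Springer, 2004.

\bibitem[Ca]{Ca} F.\ Caucci, {\it Syzygies of Kummer varieties}, arXiv:2303.15392.

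\bibitem[Co]{Co} A.\ Coble, {\it Algebraic geometry and theta functions},
Amer.\ Math.\ Soc.\ Colloq.\ Publ.\ {\bf 10}, 1929.

\bibitem[DS]{DS} F.\ Dalla Piazza, R.\ Salvati Manni, {\it On the Coble quartic and Fourier-Jacobi
expansion of theta relations}, arXiv:1304.7659.

\bibitem[vG]{vG} B.\ van Geemen, {\it Some equations for the universal Kummer variety},
Trans.\ Amer.\ Math.\ Soc.\ {\bf 368} (2016) 209--225; arXiv:1307.2463.

\bibitem[GS]{GS} S.\ Grushevsky, R.\ Salvati Manni, {\it On the Coble quartic},
Amer.\ J.\ Math.\ {\bf 137} (2015) 765--790.

\bibitem[Ke]{Ke} G.\ Kempf, {\it Projective coordinate rings of abelian varieties}, in: Algebraic
analysis, geometry and number theory, Johns Hopkins Univ.\ Press, 1989.

\bibitem[Kh]{Kh} A.\ Khaled, {\it \'Equations des vari\'et\'es de Kummer},
Math.\ Ann.\ {\bf 295} (1993) 685--701.

\bibitem[Ko]{Ko} S.\ Koizumi, {\it Theta relations and projective normality of abelian varieties},
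Amer.\ J.\ Math.\ {\bf 98} (1976) 865--889.

\bibitem[L]{L} Y.\ Laszlo, {\it Local structure of the moduli space of vector bundles over curves},
Comment.\ Math.\ Helv.\ {\bf 71} (1996) 373--401.

\bibitem[NR]{NR} M.S.\ Narasimhan, S.\ Ramanan, {\it $2\theta$-linear systems on abelian varieties},
in: Vector bundles on algebraic varieties, Oxford Univ.\ Press, 1987, 415--427.

\bibitem[P]{P} G.\ Pareschi, {\it Syzygies of abelian varieties},
J.\ Amer.\ Math.\ Soc.\ {\bf 13} (2000) 651--664.

\bibitem[PP]{PP} G.\ Pareschi, M.\ Popa, {\it Regularity on abelian varieties II: basic results on
linear series and defining equations}, J.\ Algebraic Geom.\ {\bf 13} (2004) 167--193.

\bibitem[RSSS]{RSSS} Q.\ Ren, S.\ Sam, G.\ Schrader, B.\ Sturmfels, {\it The universal Kummer
threefold}, Exp.\ Math.\ {\bf 22} (2013) 327--362; arXiv:1208.1229.

\bibitem[Sa]{Sa} R.\ Sasaki, {\it Bounds on the degree of the equations defining Kummer varieties},
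J.\ Math.\ Soc.\ Japan {\bf 33} (1981) 323--333.

\bibitem[T]{T} S.\ Tirabassi, {\it Syzygies and equations of Kummer varieties}, arXiv:1205.1310.

\end{thebibliography}

\end{document}
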